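\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\n}{{\mathcal N}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}

\begin{document}

\title[Maximal inequalities without doubling]
{Noncommutative maximal inequalities without doubling and Hermite polynomial expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study semi-commutative harmonic analysis for measures that are not doubling. In the first part, we prove a covering lemma for projections. It shows that the centred Hardy--Littlewood averages of operator-valued functions are of weak type $(1,1)$ for every Radon measure on $\R^d$, with a constant depending only on $d$, and it gives a noncommutative form of Besicovitch's differentiation theorem. In the second part, we prove the operator-valued weak type $(1,1)$ maximal inequality for every nondegenerate Ornstein--Uhlenbeck semigroup, and hence for the Abel means of Hermite polynomial expansions. The same covering argument yields a pointwise ergodic theorem for arbitrary actions of $\Z^d$ on a finite von Neumann algebra, with no invariance of the trace.
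\end{abstract}

\maketitle

\section{Introduction}

Maximal inequalities are among the basic tools of noncommutative harmonic analysis. The earliest are the weak type $(1,1)$ estimates of Cuculescu \cite{Cuc} for martingales and of Yeadon \cite{Y} for ergodic averages. Their $L_p$ counterparts were found by Junge \cite{J} and by Junge and Xu \cite{JX}. Mei \cite{M} deduced from the martingale case a Hardy--Littlewood maximal inequality for operator-valued functions on $\R^d$, and Hong, Liao and Wang \cite{HLW} extended it to doubling metric measure spaces. Many later results reduce to Mei's inequality. In particular, B.~Xu \cite{Xu} treated Bochner--Riesz means of operator-valued expansions in Hermite functions by dominating their kernels by positive averaging kernels, and then intersecting the projections which control the averages.

The proofs in \cite{M,HLW} place each ball inside an atom of comparable measure, taken from one of finitely many filtrations. This device replaces the classical covering lemmas, and it is where doubling enters. Singular integrals have since been treated for nondoubling measures of polynomial growth \cite{CP,CCP}, and weak type maximal estimates are now known for very general convolution operators \cite{HWWX}. To our knowledge, however, the averaging inequality for a general measure has remained open. A comparison with atoms cannot settle it: such a comparison does not see the centre of the ball, and the uncentred maximal operator is not of weak type $(1,1)$ even for the Gaussian measure in the plane \cite{Sj2}.

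Our aim is to remove the doubling condition, and then to carry the domination method of \cite{Xu} over to expansions in Hermite \emph{polynomials}, where the underlying measure is Gaussian.

Let us recall the classical results. Fix a norm on $\R^d$, with closed balls $B(x,r)$, and a Radon measure $\mu$. For $x$ in the support of $\mu$, put
\begin{equation}\label{avg}
A_rf(x)=\frac1{\mu(B(x,r))}\int_{B(x,r)}f\,d\mu .
\end{equation}
Besicovitch's covering theorem \cite{B} gives
\begin{equation}\label{bes1}
\mu\Big\{\sup_{r>0}|A_rf|>\lambda\Big\}\le \frac{C_d}{\lambda}\|f\|_{L_1(\mu)},
\end{equation}
and therefore, for $f\in L_1(\mu)$,
\begin{equation}\label{bes2}
A_rf\to f\quad \mu\mbox{-a.e. as } r\to0.
\end{equation}

Now let $\gamma$ be the standard Gaussian measure, and let $\Pi_n$ be the orthogonal projection of $L_2(\gamma)$ onto the span of the Hermite polynomials of degree $n$. The Abel means $O_t=\sum_n e^{-tn}\Pi_n$ form the Ornstein--Uhlenbeck semigroup. Muckenhoupt \cite{Mu} for $d=1$, and Sj\"ogren \cite{Sj1} for all $d$, proved that
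\begin{equation}\label{sjo}
\gamma\Big\{\sup_{t>0}|O_tf|>\lambda\Big\}\le \frac{C_d}{\lambda}\|f\|_{L_1(\gamma)}.
\end{equation}
Casarino, Ciatti and Sj\"ogren \cite{CCS} extended (\ref{sjo}) to general, possibly nonsymmetric, Ornstein--Uhlenbeck semigroups. For operator-valued functions, the theory of semigroups gives the $L_p$ maximal inequality for $p>1$ \cite{JX,Bek}, and in the symmetric case extrapolation reaches $L\log^2L$ \cite{Hu}. We know of no result at the endpoint $L_1$.

In Section 3, we prove the noncommutative analogues of (\ref{bes1}) and (\ref{bes2}) for every Radon measure (see Theorem \ref{besic}). The $L_p$ estimates obtained there appear to be new as well. The main ingredient is a covering lemma (see Lemma \ref{cover}) which combines the greedy selection of Besicovitch with the spectral projections of Cuculescu. We select pairs consisting of a ball and a projection. A ball may be selected even though its centre has already been covered, provided that its projection is orthogonal to those of the covering balls. Bounded overlap then becomes an operator inequality, and no filtration is needed.

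In Section 4, we prove the noncommutative analogue of (\ref{sjo}), in the full generality of \cite{CCS} (see Theorem \ref{ou}). Following \cite{Xu}, we dominate the Mehler kernel by a rapidly convergent sum of positive averaging kernels. The local averages are handled by Theorem \ref{besic}. The global ones are taken over sets far from the point of evaluation, and for them we use the covering lemma once more. The geometry of this step comes from Sj\"ogren's forbidden zones \cite{Sj1} and from the polar coordinates of \cite{CCS}.

In Section 5, we turn to the ergodic counterpart of (\ref{bes1}). The ergodic theorem without an invariant measure is due to Hurewicz \cite{Hur} for $\Z$, and to Feldman \cite{F} and Hochman \cite{Ho} for $\Z^d$. The noncommutative pointwise theorems for group actions, such as those of \cite{Lan,HLW,CW}, assume an invariant trace or state. We prove the theorem of Feldman and Hochman for every action of $\Z^d$ on a finite von Neumann algebra (see Theorem \ref{erg}).

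\textbf{Notation:} We write $X\lesssim Y$ if $X\le CY$, for numbers or for positive operators. The constant $C$ may depend on the dimension, and in Section 4 on the semigroup. It never depends on the von Neumann algebra. For a projection $e$, we put $e^\perp=1-e$.

\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. We denote by $L_0(\M)$ the algebra of $\tau$-measurable operators, by $L_p(\M)$ the associated $L_p$-spaces, and by $\mathcal S_\M$ the ideal of elements of $\M$ whose support has finite trace; see \cite{FK,PX}. Given a $\sigma$-finite measure space $(\Omega,\mu)$, we equip $\n=L_\infty(\Omega)\overline\otimes\M$ with the trace $\varphi=\int\otimes\,\tau$. Then $L_p(\n)=L_p(\Omega;L_p(\M))$ for $1\le p<\infty$.

We shall use two elementary facts. For countably many projections,
\begin{equation}\label{subadd}
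\tau\Big(\bigvee_jp_j\Big)\le\sum_j\tau(p_j).
\end{equation}
If $a\in L_1(\M)_+$, $\lambda>0$ and $q\le q'$ are projections, then
\begin{equation}\label{mono}
\tau\big(\chi_{(\lambda,\infty)}(qaq)\big)\le\tau\big(\chi_{(\lambda,\infty)}(q'aq')\big).
\end{equation}
Indeed, $qaq=q(q'aq')q$, and multiplication by contractions does not increase the generalized singular numbers \cite[Lemma 2.5]{FK}.

\subsection{Maximal inequalities}
In the rest of this section, $(\A,\varphi)$ is any von Neumann algebra with a normal semifinite faithful trace.

\begin{defi}\rm
Let $(T_i)_{i\in I}$ be a family of positive linear maps from $L_1(\A)+\A$ to $L_0(\A)$.
\begin{itemize}
\item[(i)] The family is of \emph{weak type $(1,1)$} with constant $C$ if, for all $f\in L_1(\A)_+$ and $\lambda>0$, there is a projection $e\in\A$ with
$$e(T_if)e\le\lambda\ \mbox{ for all } i\in I\quad\mbox{and}\quad\varphi(e^\perp)\le C\|f\|_1/\lambda.$$
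\item[(ii)] It is of \emph{strong type $(p,p)$} with constant $C$ if, for all $f\in L_p(\A)_+$, there is $a\in L_p(\A)_+$ with $T_if\le a$ for all $i$ and $\|a\|_p\le C\|f\|_p$.
\end{itemize}
\end{defi}

The following compactness argument goes back to \cite{Y}.

\begin{lem}\label{finite}\rm
If every finite subfamily of $(T_i)_{i\in I}$ is of weak type $(1,1)$ with constant $C$, then the whole family is of weak type $(1,1)$ with constant $8C$.
\end{lem}

\begin{proof}
Fix $f\ge0$ and $\lambda>0$. For finite $J\subset I$, choose $e_J$ with $e_J(T_if)e_J\le\lambda/4$ for $i\in J$ and $\varphi(e_J^\perp)\le4C\|f\|_1/\lambda$. Let $z$ be a weak$^*$ cluster point of the net $(e_J)$. Then $0\le z\le1$, and $\varphi(1-z)\le4C\|f\|_1/\lambda$ by lower semicontinuity.

Put $b=\min(T_if,n)^{1/2}$. We have $\|be_J\|_\infty\le\sqrt\lambda/2$ as soon as $i\in J$, so $\|bz\|_\infty\le\sqrt\lambda/2$. The projection $e=\chi_{[1/2,1]}(z)$ equals $zw$ with $\|w\|_\infty\le2$. Hence $\|be\|_\infty\le\sqrt\lambda$, and letting $n\to\infty$ gives $e(T_if)e\le\lambda$. Finally, $e^\perp\le2(1-z)$.
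\end{proof}

\subsection{Almost uniform convergence}
A net $(x_i)$ in $L_0(\A)$ converges \emph{bilaterally almost uniformly} (b.a.u.) to $x$ if, for each $\varepsilon>0$, there is a projection $e$ with $\varphi(e^\perp)<\varepsilon$ and $\|e(x_i-x)e\|_\infty\to0$. The consequences of a weak type estimate that we need are standard.

\begin{prop}\label{conseq}\rm
Let $(T_i)$ be a net of positive unital maps which is of weak type $(1,1)$ with constant $C$.
\begin{itemize}
\item[(i)] For $1<p<\infty$, it is of strong type $(p,p)$ with constant at most an absolute multiple of $C^{1/p}p^2/(p-1)^2$.
\item[(ii)] Let $T$ be a linear map which is contractive on $L_1(\A)$ and on $\A$. If $T_ig\to Tg$ b.a.u. for all $g$ in a dense subset of $L_1(\A)$, then $T_if\to Tf$ b.a.u. for all $f\in L_p(\A)$, $1\le p<\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is the Marcinkiewicz theorem of Junge and Xu \cite[Theorem 3.1]{JX}, applied between the exponents $1$ and $\infty$.

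For (ii), fix $\varepsilon>0$. For each $k\ge1$, write $f=g_k+h_k+w_k$ with $g_k$ in the dense subset, $\|h_k\|_1\le\varepsilon4^{-k}$ and $\|w_k\|_\infty\le2^{-k}$. Split $h_k$ and $Th_k$ into four positive parts. The weak type estimate, Chebyshev's inequality and the hypothesis give a projection $e_k$ such that $\varphi(e_k^\perp)\lesssim(C+1)\varepsilon2^{-k}$,
$$\sup_i\|e_k(T_ih_k-Th_k)e_k\|_\infty\lesssim2^{-k}\quad\mbox{and}\quad\|e_k(T_ig_k-Tg_k)e_k\|_\infty\to0.$$
Then $e=\bigwedge_ke_k$ satisfies $\varphi(e^\perp)\lesssim(C+1)\varepsilon$ and $\limsup_i\|e(T_if-Tf)e\|_\infty\lesssim2^{-k}$ for every $k$.
\end{proof}

\section{Centred averages for Radon measures}

In this section, we establish the covering lemma and apply it to the averages (\ref{avg}).

\subsection{A covering lemma}
Let $(\Omega,\mu)$ be a $\sigma$-finite measure space and $I$ an arbitrary index set. Suppose that each $i\in I$ comes with a point $x_i\in\Omega$, two measurable sets $S_i$ and $D_i$, a number $m_i>0$, and an integer $n_i\ge1$, called its \emph{rank}. We integrate over $S_i$, evaluate at $x_i$, and discard a projection over $D_i$.

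\begin{lem}\label{cover}\rm
Assume that the following two conditions hold.
\begin{itemize}
\item[(a)] $\mu(D_i)\le Km_i$ for every $i\in I$.
\item[(b)] For every $u\in\Omega$, the set $\{i:u\in S_i\}$ can be divided into at most $N$ classes so that $x_j\in D_i$ whenever $i,j$ lie in the same class and $n_i\le n_j$ (including when $i=j$).
\end{itemize}
Let $f\in L_1(\n)_+$ and $\lambda>0$, and put $a_i=m_i^{-1}\int_{S_i}f\,d\mu$. Then there is a projection $e\in\n$, given by an everywhere defined function $x\mapsto e(x)$, such that
$$e(x_i)a_ie(x_i)\le\lambda\ \mbox{ for all }i\in I\quad\mbox{and}\quad\varphi(e^\perp)\le KN\frac{\|f\|_1}{\lambda}.$$
\end{lem}

\begin{proof}
We divide the proof into three steps.

\medskip\noindent{\it Step 1: the selection.}
Let $\cL$ be a countable list of pairs $(i,p)$, where $i\in I$ and $p$ is a projection of $\M$. An index may occur more than once. Define
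$$q_\cL(x)=1-\bigvee\big\{p:(i,p)\in\cL,\ x\in D_i\big\},\qquad
\pi_\cL(i)=\chi_{(\lambda,\infty)}\big(q_\cL(x_i)a_iq_\cL(x_i)\big).$$
Then $\pi_\cL(i)\le q_\cL(x_i)$, and therefore
\begin{equation}\label{cheb}
\lambda m_i\tau(\pi_\cL(i))\le\tau\Big(\pi_\cL(i)\int_{S_i}f\,d\mu\Big)\le\|f\|_1.
\end{equation}
By (\ref{mono}), $\tau(\pi_\cL(i))$ can only decrease when the list grows.

Start with the empty list and treat the ranks $n=1,2,\dots$ in turn. At rank $n$, let $\cL$ be the current list and put
$$\sigma_n(\cL)=\sup\{m_i\tau(\pi_\cL(i)):n_i=n\},$$
with $\sup\emptyset=0$. This is finite by (\ref{cheb}). If $\sigma_n(\cL)=0$, pass to the next rank. Otherwise choose $i$ of rank $n$ with $m_i\tau(\pi_\cL(i))>\sigma_n(\cL)/2$, append $(i,\pi_\cL(i))$ to the list, and repeat. If this never stops, keep all the pairs so obtained and then pass to the next rank.

We obtain a countable list $\cL_\infty=((i_s,p_s))_s$, ordered by the time of selection. The ranks are nondecreasing along this list.

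\medskip\noindent{\it Step 2: bounded overlap.}
We claim that
\begin{equation}\label{overlap}
\sum_s\chi_{S_{i_s}}(u)\,p_s\le N\quad\mbox{for every }u\in\Omega.
\end{equation}
Suppose that $s$ precedes $s'$, that $u\in S_{i_s}\cap S_{i_{s'}}$, and that $i_s,i_{s'}$ lie in the same class for $u$. By (b), $x_{i_{s'}}\in D_{i_s}$. If $\cL$ is the list just before the selection of $s'$, it follows that
$$p_{s'}\le q_\cL(x_{i_{s'}})\le1-p_s.$$
So the projections in each class are pairwise orthogonal, which proves (\ref{overlap}). Summing the first inequality in (\ref{cheb}) over the selected pairs, we get
\begin{equation}\label{total}
\lambda\sum_sm_{i_s}\tau(p_s)\le\int_\Omega\sum_s\chi_{S_{i_s}}(u)\,\tau(p_sf(u))\,d\mu(u)\le N\|f\|_1.
\end{equation}

\medskip\noindent{\it Step 3: the projection.}
Put $e(x)=q_{\cL_\infty}(x)$. By (\ref{subadd}),
$$\tau(e(x)^\perp)\le\sum_s\chi_{D_{i_s}}(x)\tau(p_s).$$
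By (a) and (\ref{total}), the right side has integral at most $KN\|f\|_1/\lambda$. If we enumerate the list by the integers and keep its first $k$ pairs, the corresponding function $e_k$ is simple, and $e_k(x)$ decreases to $e(x)$ for each $x$. Hence $e_k^\perp\to e^\perp$ in $L_1(\Omega;L_1(\M))$. So $e$ is a projection of $\n$ with the required trace estimate.

Finally, fix $i\in I$, of rank $n$. For every list $\cL$ met during the treatment of rank $n$, we have
$$m_i\tau(\pi_{\cL_\infty}(i))\le m_i\tau(\pi_\cL(i))\le\sigma_n(\cL).$$
If that treatment stopped, one of these numbers $\sigma_n(\cL)$ is zero. If it did not, each of them is less than twice the term $m_{i_s}\tau(p_s)$ selected next, and these terms tend to zero by (\ref{total}). In both cases $\pi_{\cL_\infty}(i)=0$, that is, $e(x_i)a_ie(x_i)\le\lambda$.
\end{proof}

\subsection{Maximal inequality and pointwise convergence}
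Fix a norm $\|\cdot\|$ on $\R^d$. Let $N$ be the least number of closed sets of diameter at most $1$ needed to cover its unit sphere. A maximal $1/2$-separated subset of the sphere has at most $5^d$ points, so $N\le5^d$. Let $\Gamma_1,\dots,\Gamma_N$ be the cones over these sets. Then
\begin{equation}\label{cone}
\|v-w\|\le\max(\|v\|,\|w\|)\quad\mbox{for }v,w\in\Gamma_l .
\end{equation}
Indeed, if $v=s\theta$ and $w=t\theta'$ with unit vectors $\theta,\theta'$, $\|\theta-\theta'\|\le1$ and $0\le t\le s$, then $\|v-w\|\le(s-t)+t\|\theta-\theta'\|\le s$.

Let $\mu$ be a Radon measure on $\R^d$, let $\Omega$ be its support, and let $\n=L_\infty(\Omega,\mu)\overline\otimes\M$. The maps $A_r$ of (\ref{avg}) are positive and unital on $\n$. By (\ref{cone}), each ball $B(u,r)$ is a union of $N$ sets of diameter at most $r$. This gives $\int_{B(u,r)}\mu(B(x,r))^{-1}d\mu(x)\le N$, so $A_r$ has norm at most $N$ on $L_1(\n)$.

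\begin{thm}\label{besic}\rm
Let $\mu$ be any Radon measure on $\R^d$.
\begin{enumerate}
\item[(i)] For $f\in L_1(\n)_+$ and $\lambda>0$, there is a projection $e\in\n$ such that
$$e(A_rf)e\le\lambda\ \mbox{ for all }r>0\quad\mbox{and}\quad\varphi(e^\perp)\le8N\frac{\|f\|_1}\lambda.$$
\item[(ii)] For $1<p<\infty$, the family $(A_r)_{r>0}$ is of strong type $(p,p)$, with constant at most an absolute multiple of $N^{1/p}p^2/(p-1)^2$.
\item[(iii)] For $f\in L_p(\n)$ with $1\le p<\infty$,
$$A_rf\xrightarrow{\rm b.a.u.}f\ \mbox{ as }\ r\to0.$$
\end{enumerate}
\end{thm}

\begin{proof}
(i) Fix finitely many radii $r_1>\dots>r_M$. We apply Lemma \ref{cover} with $I=\Omega\times\{1,\dots,M\}$. For $i=(x,n)$, put
$$x_i=x,\quad S_i=D_i=B(x,r_n)\cap\Omega,\quad m_i=\mu(S_i),\quad n_i=n.$$
Condition (a) holds with $K=1$.

Given $u$, assign each $i$ with $u\in S_i$ to a cone $\Gamma_l$ containing $x_i-u$. Suppose that $i$ and $j$ are assigned to the same cone and $n_i\le n_j$. Then (\ref{cone}) gives
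$$\|x_i-x_j\|\le\max(\|x_i-u\|,\|x_j-u\|)\le r_{n_i}.$$
So $x_j\in D_i$, and (b) holds. Thus every finite subfamily of $(A_r)$ is of weak type $(1,1)$ with constant $N$, and Lemma \ref{finite} proves (i).

(ii) and (iii). If $g\in C_c(\R^d)\otimes\mathcal S_\M$, then $\|A_rg-g\|_\infty\to0$ by uniform continuity. Such functions are dense in $L_1(\n)$, so both assertions follow from Proposition \ref{conseq}.
\end{proof}

\begin{rk}\rm
(i) For cubes, the orthants give $N\le2^d$. The constant $2^d$ that we obtain for finitely many radii is optimal, already for scalar functions. To see this, take $\mu=\varepsilon\delta_0+\sum_{v\in\{\pm1\}^d}\delta_v$, $f=\chi_{\{0\}}/\varepsilon$ and $r=1$, and let $\varepsilon\to0$.

(ii) On a doubling metric measure space, one may take $S_i=B(x,r)$, $D_i=B(x,2r)$ and a single class. This gives a proof of the weak type inequalities of \cite{M,HLW} that uses no martingales.
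\end{rk}

\section{Ornstein--Uhlenbeck semigroups}

In this section, we prove the endpoint maximal inequality for Hermite polynomial expansions and their nonsymmetric relatives. Let $Q$ be a real, symmetric, positive definite $d\times d$ matrix, and let $B$ be a real $d\times d$ matrix whose eigenvalues have negative real parts. For $0<t\le\infty$, let $\gamma_t$ be the centred Gaussian measure with covariance
$$Q_t=\int_0^te^{sB}Qe^{sB^*}ds.$$
The Ornstein--Uhlenbeck semigroup is defined by
$$O_tf(x)=\int_{\R^d}f(e^{tB}x+y)\,d\gamma_t(y).$$
It preserves the measure $\gamma=\gamma_\infty$. The choice $Q=2I$, $B=-I$ gives the Abel means of the introduction. We put $\n=L_\infty(\R^d,\gamma)\overline\otimes\M$.

\begin{thm}\label{ou}\rm
The following assertions hold, with constants depending only on $d$, $Q$, $B$ and $p$.
\begin{enumerate}
\item[(i)] For $f\in L_1(\n)_+$ and $\lambda>0$, there is a projection $e\in\n$ such that
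$$e(O_tf)e\le\lambda\ \mbox{ for all }t>0\quad\mbox{and}\quad\varphi(e^\perp)\lesssim\frac{\|f\|_1}\lambda.$$
\item[(ii)] For $1<p<\infty$, the family $(O_t)_{t>0}$ is of strong type $(p,p)$.
\item[(iii)] For $f\in L_p(\n)$ with $1\le p<\infty$,
$$O_tf\xrightarrow{\rm b.a.u.}f\ \mbox{ as }\ t\to0.$$
\end{enumerate}
\end{thm}

The proof rests on the two scalar lemmas of the next subsection.

\subsection{Domination of the Mehler kernel}
After a linear change of variables, we may assume that $Q_\infty=I$. Then $\gamma$ is the standard Gaussian measure and $B+B^*=-Q$. We use the Euclidean norm $|\cdot|$, and $A_r$ now denotes the corresponding average (\ref{avg}) for $\mu=\gamma$. Put
$$V_t=e^{tB^*}\quad(t\in\R),\qquad\rho(t)=\min(\sqrt t,1)\quad(t>0).$$
For $k\ge1$, define
$$S_k(x,t)=\{u:|x-V_tu|\le k\rho(t)\},\qquad m(x,t)=\rho(t)^de^{-|x|^2/2},$$
and
$$T_{k,t}f(x)=\frac1{m(x,t)}\int_{S_k(x,t)}f\,d\gamma .$$
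By Fubini's theorem, $\|T_{k,t}f\|_1\lesssim k^d\|f\|_1$. The \emph{global region} at time $t$ is
$$G_t=\{x:|x|\rho(t)>1\}.$$

\begin{lem}\label{dom}\rm
There are constants $c,C_0>0$ such that, for all $f\in L_1(\n)_+$ and $t>0$,
\begin{equation}\label{domin}
O_tf\lesssim\int f\,d\gamma+\sum_{k\ge1}k^de^{C_0k-ck^2}A_{C_0k\rho(t)}f+\sum_{k\ge1}e^{-ck^2}\chi_{G_t}T_{k,t}f .
\end{equation}
Both series converge in $L_1(\n)$.
\end{lem}

For $x\in G_t$, put $r(x)=\lfloor|x|^2\rfloor^{1/2}$, so that $r(x)\ge1$. Given a constant $C_1$, we attach to $(x,t)$ the zone
$$D_k(x,t)=\big\{V_{-s}z:\ s\ge0,\ |z|=r(x),\ |z-x|\le C_1k^2\rho(t)\big\}.$$
This is a tube which starts from a spherical cap near $x$ and follows the flow outwards. It is $\sigma$-compact, hence measurable.

\begin{lem}\label{zone}\rm
The constant $C_1$ can be chosen so that the following hold for all $k\ge1$, $t>0$ and $x\in G_t$.
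\begin{enumerate}
\item[(i)] $\gamma(D_k(x,t))\lesssim k^{2d-2}m(x,t)$.
\item[(ii)] If $t'>0$, $|x'|\ge r(x)$ and $S_k(x,t)\cap S_k(x',t')\ne\emptyset$, then $x'\in D_k(x,t)$.
\end{enumerate}
\end{lem}

Both lemmas are proved in the Appendix.

\subsection{Proof of Theorem \ref{ou}}

\begin{proof}[Proof of Theorem \ref{ou}]
(i) Fix $f\in L_1(\n)_+$ and $\lambda>0$. We control the three terms of (\ref{domin}) in turn.

The operator $a=\int f\,d\gamma$ belongs to $L_1(\M)_+$ and has trace $\|f\|_1$. So the projection $e'=1\otimes\chi_{[0,\lambda]}(a)$ satisfies
$$e'ae'\le\lambda\quad\mbox{and}\quad\varphi(e'^\perp)\le\|f\|_1/\lambda .$$

Theorem \ref{besic}, applied to $\gamma$, gives a projection $e''$ with
$$e''(A_rf)e''\le\lambda\ \mbox{ for all }r>0\quad\mbox{and}\quad\varphi(e''^\perp)\lesssim\|f\|_1/\lambda .$$

For the third term, fix $k\ge1$. We apply Lemma \ref{cover} with $I=\{(x,t):t>0,\ x\in G_t\}$. For $i=(x,t)$, put
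$$x_i=x,\quad S_i=S_k(x,t),\quad D_i=D_k(x,t),\quad m_i=m(x,t),\quad n_i=\lfloor|x|^2\rfloor .$$
Thus points near the origin are treated first. By Lemma \ref{zone} (i), condition (a) holds with $K\lesssim k^{2d-2}$. If $j=(x',t')$ and $n_i\le n_j$, then $|x'|\ge r(x)$. So, by Lemma \ref{zone} (ii), condition (b) holds with $N=1$. Using the level $k^{2d}\lambda$, we obtain a projection $e_k$ such that
$$e_k(\chi_{G_t}T_{k,t}f)e_k\le k^{2d}\lambda\ \mbox{ for all }t>0\quad\mbox{and}\quad\varphi(e_k^\perp)\lesssim k^{-2}\|f\|_1/\lambda .$$

Let $e=e'\wedge e''\wedge\bigwedge_{k\ge1}e_k$. Then $\varphi(e^\perp)\lesssim\|f\|_1/\lambda$. Compressing (\ref{domin}) by $e$, we find that for every $t>0$,
$$e(O_tf)e\lesssim\lambda\Big(1+\sum_{k\ge1}k^de^{C_0k-ck^2}+\sum_{k\ge1}k^{2d}e^{-ck^2}\Big)\lesssim\lambda .$$
Rescaling $\lambda$ proves (i).

(ii) and (iii). Let $h\in C_c(\R^d)$. By uniform continuity, $O_th-h(e^{tB}\cdot)\to0$ uniformly as $t\to0$. Since $h$ has compact support, we also have $h(e^{tB}\cdot)\to h$ uniformly. Hence $\|O_tg-g\|_\infty\to0$ for $g\in C_c(\R^d)\otimes\mathcal S_\M$, and Proposition \ref{conseq} applies.
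\end{proof}

\section{Actions without an invariant trace}

In this section, $\M$ is a finite von Neumann algebra with a faithful normal tracial state $\tau$, and $\alpha$ is an action of $\Z^d$ on $\M$ by $*$-automorphisms. We do not assume that $\alpha$ preserves $\tau$.

Each $\tau\circ\alpha_{-g}$ is again a faithful normal tracial state. So there is a central $\omega_g\in L_1(\M)_+$, of support $1$, with $\tau(\omega_gy)=\tau(\alpha_{-g}(y))$ for $y\in\M$. The maps
$$U_gf=\omega_g\alpha_g(f)$$
are the preadjoints of the $\alpha_{-g}$. They form a representation of $\Z^d$ by positive isometries of $L_1(\M)$.

Fix a norm on $\R^d$, with $N$ and $\Gamma_l$ as in Section 3, and let $B_n=\{g\in\Z^d:\|g\|\le n\}$. The ratio averages are
$$R_nf=W_n^{-1}\sum_{g\in B_n}U_gf,\qquad\mbox{where }W_n=\sum_{g\in B_n}\omega_g .$$
They are positive and unital. Let $\mathcal E$ be the $\tau$-preserving conditional expectation onto the fixed point algebra $\M^\alpha$.

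\begin{thm}\label{erg}\rm
\begin{enumerate}
\item[(i)] The family $(R_n)_{n\ge1}$ is of weak type $(1,1)$ with constant $16N$, and of strong type $(p,p)$ for $1<p<\infty$.
\item[(ii)] For every $f\in L_1(\M)$,
$$R_nf\xrightarrow{\rm b.a.u.}\mathcal Ef\ \mbox{ as }\ n\to\infty.$$
\end{enumerate}
\end{thm}

We need the following boundary estimate from the commutative theory.

\begin{lem}[\cite{Ho}]\label{hoch}\rm
Let $\Z^d$ act nonsingularly on a standard probability space, with Radon--Nikodym derivatives $\omega_g$. Then, for each $s>0$,
$$\frac{\sum_{g\in B_{n+s}\setminus B_{n-s}}\omega_g}{\sum_{g\in B_n}\omega_g}\to0\quad\mbox{a.e. as }n\to\infty.$$
\end{lem}

This is \cite[Theorem 1.2]{Ho}, which is stated for free ergodic actions. The general case reduces to that one. Taking the product with a Bernoulli shift makes the action free and does not change $\omega_g$, and the ergodic components have the same derivatives \cite{GS}. On a component carried by a single orbit, $\sum_g\omega_g<\infty$ and the assertion is trivial.

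\begin{proof}[Proof of Theorem \ref{erg}]
(i) We combine a finite form of the covering argument with transference. Fix $f\in L_1(\M)_+$, $\lambda>0$ and $n_0\ge1$. Choose a box $F\subset\Z^d$ with $|F+B_{n_0}|\le2|F|$. List the pairs $(x_i,\ell_i)\in F\times\{1,\dots,n_0\}$ so that $\ell_i$ is nonincreasing in $i$, and put
$$S_i=x_i+B_{\ell_i},\qquad\nu_i=\sum_{g\in S_i}U_gf,\qquad\mu_i=\sum_{g\in S_i}\omega_g .$$
Define recursively
$$q_i=1-\bigvee\{p_j:j<i,\ x_i\in S_j\},\qquad p_i=\chi_{(0,\infty)}\big(q_i(\nu_i-\lambda\mu_i)q_i\big).$$
Then $p_i\le q_i$ and $\lambda\tau(\mu_ip_i)\le\tau(\nu_ip_i)$.

Suppose that $j<i$, that $g\in S_i\cap S_j$, and that $x_i-g$ and $x_j-g$ lie in the same cone. Then $x_i\in S_j$ by (\ref{cone}), so $p_ip_j=0$. Thus $\sum_{i:g\in S_i}p_i\le N$ for every $g$, and
$$\lambda\sum_i\tau(\mu_ip_i)\le\sum_{g\in F+B_{n_0}}\tau\Big(U_gf\sum_{i:g\in S_i}p_i\Big)\le2N|F|\,\|f\|_1 .$$

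For $x\in F$, let $e_x=1-\bigvee\{p_j:x\in S_j\}$. Since $\tau(\omega_x\,\cdot)$ is a trace, (\ref{subadd}) gives
$$\sum_{x\in F}\tau(\omega_xe_x^\perp)\le\sum_j\tau(\mu_jp_j).$$
We may therefore fix $x\in F$ with $\tau(\omega_xe_x^\perp)\le2N\|f\|_1/\lambda$.

If $(x_i,\ell_i)=(x,n)$, then $e_x\le q_i-p_i$, and so $e_x\nu_ie_x\le\lambda\mu_ie_x$. Here
$$\nu_i=\omega_x\alpha_x(W_nR_nf)\quad\mbox{and}\quad\mu_i=\omega_x\alpha_x(W_n).$$
Dividing by the central element $\mu_i$, we get $e_x\alpha_x(R_nf)e_x\le\lambda$. Hence $e=\alpha_{-x}(e_x)$ satisfies
$$e(R_nf)e\le\lambda\ \mbox{ for }n\le n_0\quad\mbox{and}\quad\tau(e^\perp)=\tau(\omega_xe_x^\perp)\le2N\|f\|_1/\lambda .$$
Lemma \ref{finite} and Proposition \ref{conseq} (i) complete the proof of (i).

(ii) Let $\mathcal D$ be the linear span of $\M^\alpha$ and of the elements $y-U_gy$, with $y\in\M$ and $g\in\Z^d$. Suppose that $z\in\M$ annihilates $\mathcal D$. Then $\alpha_{-g}(z)=z$ for all $g$. So $z^*\in\M^\alpha$, whence $\tau(zz^*)=0$ and $z=0$. Therefore $\mathcal D$ is dense in $L_1(\M)$, and by Proposition \ref{conseq} (ii) it suffices to prove convergence on $\mathcal D$.

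For $f\in\M^\alpha$, we have $R_nf=f=\mathcal Ef$. Now let $f=y-U_gy$. Then $\tau(zf)=0$ for all $z\in\M^\alpha$, so $\mathcal Ef=0$. After cancellation,
$$R_nf=\sum_{h\in B_n\triangle(g+B_n)}\pm W_n^{-1}\omega_h\,\alpha_h(y).$$
Put $\varepsilon_n=W_n^{-1}\sum_{h\in B_n\triangle(g+B_n)}\omega_h$. For each central projection $e$, it follows that
$$\|e(R_nf)e\|_\infty\le\|y\|_\infty\|e\varepsilon_n\|_\infty .$$
The $\omega_h$ generate a countably generated subalgebra of the centre. It is $\alpha$-invariant, because $\omega_g\alpha_g(\omega_h)=\omega_{g+h}$. Lemma \ref{hoch} applies to this subalgebra and gives $\varepsilon_n\to0$ almost everywhere. By Egorov's theorem, $R_nf\to0$ b.a.u.
\end{proof}

\section*{Appendix. Proof of Lemma \ref{dom} and Lemma \ref{zone}}

Let $\Lambda=\|B\|$, and choose $b>0$ with $Q\ge2bI$. Since $B+B^*=-Q$, for $u\ne0$ we have
$$b|V_su|\le-\frac d{ds}|V_su|\le\Big|\frac d{ds}V_su\Big|\le\Lambda|V_su| .$$
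This has two consequences. First, for $s\ge0$,
\begin{equation}\label{contr}\tag{A.1}
e^{-\Lambda s}|u|\le|V_su|\le e^{-bs}|u|,
\end{equation}
and the same holds with $e^{sB}$ in place of $V_s$. Second, the flow is transversal to the spheres about the origin:
\begin{equation}\label{trans}\tag{A.2}
|V_su-V_{s'}u|\le\frac\Lambda b\,\big||V_su|-|V_{s'}u|\big|\quad\mbox{for all }s,s'\in\R .
\end{equation}

\begin{proof}[Proof of Lemma \ref{dom}]
Let $X$ and $Y$ be independent with laws $\gamma$ and $\gamma_t$. Then $U=e^{tB}X+Y$ has law $\gamma$. Given $U=u$, the vector $X$ is Gaussian with mean $V_tu$ and covariance $P_t=I-V_tV_t^*$. This gives Mehler's formula $O_tf(x)=\int K_t(x,u)f(u)\,d\gamma(u)$, where
$$K_t(x,u)=(\det P_t)^{-1/2}\exp\Big(\frac{|x|^2}2-\frac12\big\langle P_t^{-1}(x-V_tu),x-V_tu\big\rangle\Big).$$
Write $\rho=\rho(t)$. By (\ref{contr}), $1-e^{-2bt}\le P_t\le1-e^{-2\Lambda t}$, so $P_t$ is comparable to $\rho^2I$. Hence, for some $c>0$,
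\begin{equation}\label{ker}\tag{A.3}
K_t(x,u)\lesssim\frac{\exp(-2c|x-V_tu|^2/\rho^2)}{m(x,t)}\lesssim\sum_{k\ge1}e^{-ck^2}\frac{\chi_{S_k(x,t)}(u)}{m(x,t)} .
\end{equation}
Since $f\ge0$, inequalities between kernels give inequalities between operators. For $x\in G_t$, (\ref{ker}) yields the third term of (\ref{domin}).

If $x\notin G_t$ and $t>1$, then $\rho=1$ and $|x|\le1$. So $K_t(x,u)\lesssim1$, which yields the first term.

Finally, let $x\notin G_t$ and $t\le1$. Then $t|x|=\rho^2|x|\le\rho$. For $u\in S_k(x,t)$, it follows that
$$|u-x|\le|V_{-t}(V_tu-x)|+|V_{-t}x-x|\le e^\Lambda k\rho+\Lambda e^\Lambda t|x|\le C_0k\rho,$$
where $C_0=(1+\Lambda)e^\Lambda$. For $y\in B(x,C_0k\rho)$, we have $|y|^2/2\ge|x|^2/2-C_0k$, because $\rho|x|\le1$. Hence
$$\gamma(B(x,C_0k\rho))\lesssim k^de^{C_0k}m(x,t),$$
and so $T_{k,t}f(x)\lesssim k^de^{C_0k}A_{C_0k\rho}f(x)$. Together with (\ref{ker}), this yields the second term.

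The two series converge in $L_1(\n)$ by the $L_1$ bounds for $A_r$ and $T_{k,t}$ noted earlier.
\end{proof}

\begin{proof}[Proof of Lemma \ref{zone}]
Write $\rho=\rho(t)$ and $r=r(x)$. Since $0\le|x|^2-r^2<1\le r^2$ and $|x|\rho>1$, we have
\begin{equation}\label{rr}\tag{A.4}
0\le|x|-r<\rho,\qquad r^{-1}\lesssim\rho,\qquad e^{-r^2/2}\lesssim e^{-|x|^2/2}.
\end{equation}

We begin with (ii), which fixes $C_1$. Let $u\in S_k(x,t)\cap S_k(x',t')$ and put $\rho'=\rho(t')$. We claim that
\begin{equation}\label{scale}\tag{A.5}
\rho'\lesssim k\rho .
\end{equation}
This is clear if $t'\le2t$. If $t'>2t$, then $\rho\le\rho'$, and (\ref{contr}) and (\ref{rr}) give
$$|x|-\rho-k\rho'\le|x'|-k\rho'\le|V_{t'}u|\le e^{-bt'/2}|V_tu|\le e^{-bt'/2}|x|+k\rho .$$
So $(1-e^{-bt'/2})|x|\le3k\rho'$. As $\rho'^2\lesssim1-e^{-bt'/2}$, we obtain $\rho'\lesssim k/|x|<k\rho$, as claimed.

Since $|x'|\ge r$, there is $s\ge0$ such that $z=V_sx'$ has norm $r$. The map $V_s$ is a contraction, so
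$$|z-V_{t'+s}u|\le k\rho'\quad\mbox{and}\quad|x-V_tu|\le k\rho .$$
By (\ref{rr}) and (\ref{scale}), the norms of $V_{t'+s}u$ and $V_tu$ differ by at most $k\rho'+k\rho+\rho\lesssim k^2\rho$. By (\ref{trans}), the distance between these two points is also $\lesssim k^2\rho$. Hence $|z-x|\le C_1k^2\rho$, with $C_1$ depending only on $b$ and $\Lambda$. Therefore $x'=V_{-s}z\in D_k(x,t)$.

To prove (i), parametrize $\{|y|\ge r\}$ by $y=V_{-s}z$, with $s\ge0$ and $|z|=r$. With respect to $ds$ and the surface measure of the sphere, the Jacobian is
$$|\det V_{-s}|\,\frac{|\langle B^*z,z\rangle|}r\le\Lambda re^{d\Lambda s}.$$
By (\ref{contr}) and $r\ge1$,
$$\frac{|y|^2}2\ge\frac{r^2e^{2bs}}2\ge\frac{r^2}2+br^2s+b^2s^2 .$$
The cap $\{|z|=r,\ |z-x|\le C_1k^2\rho\}$ has surface measure $\lesssim(k^2\rho)^{d-1}$; when $d=1$, it has at most two points. Since $d\Lambda s-b^2s^2$ is bounded above, we conclude that
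$$\gamma(D_k(x,t))\lesssim(k^2\rho)^{d-1}\,re^{-r^2/2}\int_0^\infty e^{-br^2s}ds\lesssim(k^2\rho)^{d-1}\frac{e^{-r^2/2}}r .$$
By (\ref{rr}), the last expression is $\lesssim k^{2d-2}m(x,t)$.
\end{proof}

\end{document}
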